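\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\diff}{\mathrm{diff}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Distorted interval diffeomorphisms\\ in every finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} For every real $s>1$, we build a diffeomorphism of the closed interval that is
$C^s$-undistorted but $C^r$-distorted for all $r<s$. This settles, for the interval, all the finite cases
of a question of Navas. We also prove that a $C^1$ interval diffeomorphism is $C^1$-distorted if and only
if it has no hyperbolic fixed point, and we give a H\"older version of this criterion. Finally, we extend
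the theorem of Dinamarca and Escayola to every concave modulus of continuity weaker than Lipschitz.

\vspace{0.2cm}

\noindent{\bf Keywords:} Distorted element, interval diffeomorphism, germ, commutator, modulus of continuity.

\vspace{0.2cm}

\noindent{\bf Mathematics Subject Classification:} 20F65, 37C05, 37C85, 37E05.

\section*{Introduction}

Let $\Gamma$ be a finitely generated group, with word-length $|\cdot|$. For $f\in\Gamma$, the sequence
$|f^n|/n$ converges to its infimum, the {\em stable length} of $f$. Following Gromov \cite{Gr}, one calls
$f$ {\em distorted} when this number vanishes. An element of a general group is distorted when it is so in
some finitely generated subgroup. We say {\em $C^r$-distorted} for distorted in $\Diff^r_+([0,1])$.

In \cite{Na}, Navas asked whether, for $r<s$, a $C^s$ diffeomorphism can be $C^r$-distorted without being
$C^s$-distorted, and he gave an example on the interval for $(r,s)=(1,2)$. Dinamarca and Escayola \cite{DE}
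then obtained $C^\infty$ diffeomorphisms that are $C^{1+\alpha}$-distorted for all $\alpha<1$ but
$C^{1+bv}$-undistorted. Both works detect undistortion through the {\em asymptotic variation}
$\lim \var(\log Df^n)/n$, so they only reach pairs with $r<2\leq s$. Later results point to a negative
answer for $r\geq2$. Eynard-Bontemps and Militon \cite{EM} proved that the answer is negative for
$(r,s)=(2,\infty)$ and compactly supported maps of the line. Eynard-Bontemps and Navas \cite{EN2} gave a
finite regularity version of this, with a loss of derivatives, and showed that the Liouville cocycle
does not decide the case $(r,s)=(2,3)$. Both papers single out the germs at the endpoints as the
difficulty specific to the closed interval. We show that these germs change the answer.

\vspace{0.3cm}

\noindent{\bf Theorem A.} {\em For every real number $s>1$, some element of $\Diff^s_+([0,1])$ is
undistorted in this group but distorted in $\bigcap_{r<s}\Diff^r_+([0,1])$.}

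\vspace{0.3cm}

For $s\geq2$, our examples have zero asymptotic variation. Hence they also answer Question~2 of \cite{EN1}
in the negative, in every finite class $C^\ell$ with $\ell\geq2$.

In low regularity, we can replace examples by a characterization. A hyperbolic fixed point prevents
distortion, since it makes the subadditive quantity $\sup|\log Df^n|$ grow linearly. Whether this is the only
obstruction in class $C^1$ is Question~1 of \cite{EN1}. That paper shows that distorted elements are dense
among those without hyperbolic fixed points, and the question is recorded as open in \cite{EM,EN2}.

\vspace{0.3cm}

\noindent{\bf Theorem B.} {\em Let $f\in\Diff^1_+([0,1])$ have no hyperbolic fixed point.

\noindent{\em (i)} The map $f$ is $C^1$-distorted.

\noindent{\em (ii)} Assume that $f$ is of class $C^{1+\beta}$, with $0<\beta\leq1$, and that near each
endpoint it is either the identity, or $C^\infty$ and not infinitely tangent to the identity. Then $f$ is
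$C^{1+\alpha}$-distorted for every $\alpha<\beta$.}

\vspace{0.3cm}

Part (i) also holds on the circle (Remark \ref{circle}). The assumption on the endpoints in (ii) is met by
all real-analytic diffeomorphisms and by the examples of \cite{Na,DE}. By Theorem~A it cannot simply be
dropped, and the Appendix shows that one cannot take $\alpha=\beta$.

Our last result is the sharp form of the theorem of \cite{DE}. Given a concave modulus of continuity
$\omega$, we say that $f$ is $C^{1+\omega}$ if $|Df(x)-Df(y)|\leq C\,\omega(|x-y|)$ for some $C$. Unless
$\omega(t)/t\to\infty$ as $t\to0$, this class is contained in $C^{1+bv}$.

\vspace{0.3cm}

\noindent{\bf Theorem C.} {\em There is a $C^{1+bv}$-undistorted $C^\infty$ diffeomorphism of $[0,1]$ that is
$C^{1+\omega}$-distorted for every concave modulus $\omega$ such that $\omega(t)/t\to\infty$ as $t\to0$.}

\vspace{0.3cm}

We do not treat the case $s=\infty$ of Navas' question. Nor do we know whether (ii) holds for all $C^\infty$
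maps having a nontrivial, infinitely flat germ at an endpoint.

The obstruction behind Theorem A is algebraic: it comes from a metabelian quotient of the group of $C^s$
germs. To prove distortion, we borrow several ideas. The use of affine actions on many small intervals
comes from \cite{Na,DE}. The device of storing infinitely many maps in a few generators, and recovering them
through commutators, appears in the works of Calegari and Freedman \cite{CF} and Avila \cite{Av}. The
passage from convergence of conjugates to distortion follows the strategy of \cite{EM}. To run it with no loss
of derivatives, we give a quantitative version of Mather's argument for perfectness \cite{Ma}.

All diffeomorphisms of $[0,1]$ will preserve the orientation. For noninteger $s$, the class $C^s$ is the usual
H\"older one. We write $[a,b]=aba^{-1}b^{-1}$, and $X^t$ for the flow of a vector field $X$. A map is
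{\em supported} in a set if it is the identity outside it. A {\em flat chart} of $[a,b]$ is a $C^\infty$
diffeomorphism $z:(a,b)\to\R$ equal to $-\exp\exp(1/(x-a))$ near $a$ and to $\exp\exp(1/(b-x))$ near $b$,
as in \cite{DE}. The fields $\partial_z$ and $z\partial_z$ are infinitely flat at $a$ and $b$, so the affine
group acts through $z$ by $C^\infty$ diffeomorphisms supported in $[a,b]$.


\section{On a family of $C^s$-undistorted diffeomorphisms}\label{s-und}

In the first three sections, $s>1$ is fixed and $\kappa:=\min\{s,2s-2\}$. Note that $\kappa>s-1$.

\begin{lem}\label{obstruction}
Let $f\in\Diff^s_+([0,1])$ satisfy $Df(0)=1$. Suppose there are positive numbers $\eps_j,t_j$, with
$\eps_j\to0$ and $\eps_j^\kappa/t_j\to0$, such that
$$\frac1{t_j}\log\frac{f(\eps_jz)}{\eps_jz}\longrightarrow\zeta(z)\qquad\mbox{for all } z>0,$$
where $\zeta$ is a nonzero function with compact support in $(0,\infty)$. Then $f$ is $C^s$-undistorted.
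\end{lem}

\begin{proof}
Let $\mathcal M$ be the space of germs at $0^+$ of real functions, modulo those of the form
$\phi(x)+O(x^\kappa)$ with $\phi$ smooth at $0$. The multiplicative group $\R_{>0}$ acts on $\mathcal M$ by
$(\lambda\cdot u)(x)=u(\lambda x)$. For $g\in\Diff^s_+([0,1])$, let $c_g(x):=\log(g(x)/x)$. We claim that
\begin{equation}\label{cocycle}
c_{gh}=c_h+Dh(0)\cdot c_g\qquad\mbox{in }\mathcal M.
\end{equation}
Indeed, $c_{gh}=c_h+c_g\circ h$ as functions. Taylor's formula gives $g(x)=xQ(x)+R(x)$, where $Q$ is a
polynomial with $Q(0)>0$, $R=O(x^s)$ and $DR=O(x^{s-1})$. Thus $c_g=\log Q+\rho$ with $D\rho=O(x^{s-2})$.
Both $\log Q$ and $(\log Q)\circ h$ vanish in $\mathcal M$, because $h$ is a polynomial up to $O(x^s)$.
Finally, $h(x)-Dh(0)x=O(x^{\min\{s,2\}})$, whence $\rho(h(x))-\rho(Dh(0)x)=O(x^\kappa)$. This proves
(\ref{cocycle}).

Next, $c_f$ is not a torsion element over the group ring $\Z[\R_{>0}]$. Otherwise, we would have
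$\sum n_ic_f(\lambda_ix)=\phi(x)+O(x^\kappa)$ for distinct $\lambda_i$, nonzero integers $n_i$ and a smooth
$\phi$. Then
$$\phi(\eps_jz)/t_j\longrightarrow\tilde\zeta(z):=\sum n_i\,\zeta(\lambda_iz).$$
The function $\tilde\zeta$ has compact support. It is nonzero, since the support of the term with the smallest
$\lambda_i$ extends further to the right than the others. But if $\phi$ is infinitely flat then
$\tilde\zeta=0$, and if $\phi(x)\sim ax^d$ then $\tilde\zeta(z)=\tilde\zeta(1)z^d$. Both cases are absurd.

Now let $\Gamma\subset\Diff^s_+([0,1])$ be finitely generated and contain $f$. The group
$\Lambda:=\{Dg(0):g\in\Gamma\}$ is free abelian of finite rank, so $\Z[\Lambda]$ is an integral domain. By
(\ref{cocycle}), the classes $c_g$, $g\in\Gamma$, span a finitely generated $\Z[\Lambda]$-module
$\mathcal M_\Gamma$. Tensor it with the field of fractions, choose a linear form that does not vanish at $c_f$,
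and clear denominators. This gives a $\Z[\Lambda]$-linear map $\pi:\mathcal M_\Gamma\to\Z[\Lambda]$ with
$\pi(c_f)\neq0$. Let $L(g)$ be the sum of the absolute values of the coefficients of $\pi(c_g)$. By
(\ref{cocycle}), $L(gh)\leq L(g)+L(h)$ and $L(f^n)=nL(f)>0$. Hence $|f^n|$ grows linearly.
\end{proof}

\noindent{\bf The examples.} Fix a decreasing $C^\infty$ coordinate $y:(0,1)\to\R$, with $y=1/x$ for
$x\leq1/3$ and $y=1/(x-1)$ near $1$. The maps
$$T_h:y\mapsto y+h,\qquad\Delta:y\mapsto8y$$
are $C^\infty$ diffeomorphisms of $[0,1]$. On the $y$-line, take a flat chart $z$ of $[2,3]$. Let
$X:=\partial_z$, which we identify with a function of $y$, and let $H$ be the map $z\mapsto2z$. The group
$$\Gamma_0:=\langle T_1,\Delta,X^1,H\rangle\subset\Diff^\infty_+([0,1])$$
contains $T_h$ and $X^h$ for every dyadic rational $h$. By the affine relations, the $n^{th}$ power of each of
these elements has length $O(\log n)$.

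We call the disjoint intervals $\{8^k<y<8^{k+1}\}$, $k\in\Z$, the {\em slots}. For a diffeomorphism $v$ of the
$y$-line supported in $(1,8)$, the map $v^{\langle k\rangle}:=\Delta^kv\Delta^{-k}$ is supported in the
$k^{th}$ slot. Given $k\geq1$, we let $\eps=\eps(k):=8^{-k}$. In the variable $x$, the map
$v^{\langle k\rangle}$ is $x\mapsto\eps/v(\eps/x)$ on its slot. Therefore, if $l>r$ is an integer and
$\|v-\Id\|_{C^l}\leq1$, then
\begin{equation}\label{scale}
\|v^{\langle k\rangle}-\Id\|_{C^r([0,1])}\leq C\,\eps^{1-r}\,\|v-\Id\|_{C^l}.
\end{equation}

Let $t=t(k)$ be the power of $2$ lying in $[k\eps^\kappa,2k\eps^\kappa)$, and let $u_k:=[X^t,T_1]$. This map
equals $X^t$ on $[2,3]$ and a translate of $X^{-t}$ on $[3,4]$, so that $u_k^n=[X^{nt},T_1]$. Given large
integers $k_1<k_2<\ldots$ with $k_{j+1}-k_j\to\infty$, we set
\begin{equation}\label{def-f}
f:=\prod_{j\geq1}u_{k_j}^{\langle k_j\rangle}.
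\end{equation}
By (\ref{scale}), the $C^s$ distances of the factors to the identity are $O(k\eps^{\kappa+1-s})$, hence
summable. Thus $f\in\Diff^s_+([0,1])$ and $Df(0)=1$. Lemma \ref{obstruction} applies with $\eps_j=\eps(k_j)$,
$t_j=t(k_j)$ and $\zeta(z)=z\,(X(1/z-1)-X(1/z))$. We conclude that {\em $f$ is $C^s$-undistorted}.

\begin{rem}
For $s\geq2$, the asymptotic variation of $f$ vanishes. Indeed, each factor $f_j$ in (\ref{def-f}) is distorted
in $\Gamma_0$, so $\var(\log Df_j^n)/n\to0$. These quotients are dominated by the summable sequence
$\var(\log Df_j)$.
\end{rem}


\section{Distortion in class $C^r$ for $r<s\leq2$}

The next lemma distorts a translation using only affine maps that are close to the identity. The point is
that the words involved do not depend on the parameter $\sigma$.

\begin{lem}\label{binomial}
Let $p_+,p_-,w,g$ be homeomorphisms of $[0,1]$ supported in a union of disjoint open intervals. Suppose that
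each interval has a coordinate $z\in\R$ and a parameter $\sigma\in(0,1)$ for which
$$p_\pm(z)=(1\pm\sigma)z,\qquad w(z)=z+\sigma/2,\qquad g(z)=z+\sigma^2.$$
Then $g$ is distorted in $\langle p_+,p_-,w,g\rangle$.
\end{lem}

\begin{proof}
Expand $(A-B)(A+B)^n=\sum_{i=0}^{n+1}e_iA^iB^{n+1-i}$, where $e_i=\binom n{i-1}-\binom ni$. For $A=1+\sigma$
and $B=1-\sigma$, this sum equals $2^{n+1}\sigma$. Hence, on each interval,
$$g^{2^n}=\prod_{i=0}^{n+1}(p_+^ip_-^{n+1-i})\,w^{e_i}\,(p_+^ip_-^{n+1-i})^{-1}.$$
As $\sum|e_i|=2\binom n{\lfloor n/2\rfloor}$, this word has length $O(2^n/\sqrt n)$.
\end{proof}

Suppose that $s\leq2$. Each factor of (\ref{def-f}) acts on two intervals, and on each of them it is the
translation by $t$ in a copy of the coordinate $\pm z$. Define $p_\pm$ and $w$ on these intervals with
$\sigma:=\sqrt t=O(\sqrt k\,\eps^{s-1})$. By (\ref{scale}), their $C^r$ distance to the identity on the
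$k^{th}$ slot is $O(\sqrt k\,\eps^{s-r})$. So they are $C^r$ diffeomorphisms for every $r<s$, and Lemma
\ref{binomial} proves Theorem A for $s\leq2$.


\section{Distortion in class $C^r$ for $r<s$ and $s>2$}

For $s>2$, generators of size $\sqrt t$ are too large. We will use generators of size $t/\eps$ together with
the smooth map $T_1$, which acts on the $k^{th}$ slot as a small translation: $T_1=\Delta^kT_\eps\Delta^{-k}$.

\vspace{0.3cm}

\noindent{\bf A telescoping identity.} Given elements $v,b$ of a group and $M\geq1$, let
$$S=S(v,b,M):=v\,(bvb^{-1})\cdots(b^{M-1}vb^{1-M}),\qquad v':=b^Mvb^{-M}.$$
Then $Sv'=v\,bSb^{-1}$, which can be rewritten in either of the forms
\begin{eqnarray}
[v,b^M]&=&[S,v']\cdot v'\,[S,b]\,v'^{-1},\label{tel1}\\
v'^{-1}v&=&[\,v'^{-1}Sv',\,bv'\,].\label{tel2}
\end{eqnarray}

\noindent{\bf Computations in a single slot.} Let $\eta:=t/\eps$. This is a power of $2$ of the order of
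$k\eps^{s-1}$, so $1/\eta$ and $\eps/\eta$ are integers for large $k$. We consider sequences of smooth maps of
the $y$-line, indexed by large $k$, and we identify two sequences that eventually agree. For these, the symbol
$O(\cdot)$ refers to $k\to\infty$ and to each $C^l$ norm, with a constant depending on $l$. If the distances to
the identity of $v_1,\ldots,v_M$ add up to $O(\delta)$, where $\delta\to0$ and $M$ may depend on $k$, then
\begin{equation}\label{linear}
v_1^{\pm1}\cdots v_M^{\pm1}=\Id+\sum\pm(v_i-\Id)+O(\delta^2).
\end{equation}
This follows by induction from the bound $\|\phi\circ v-\phi\|_{C^l}\leq C\|\phi\|_{C^{l+1}}\|v-\Id\|_{C^l}$,
valid for $v$ near the identity.

Let $\cN$ be the group of sequences of diffeomorphisms $v=\Id+O(\eta)$ whose terms are supported in a common
compact subset of $(1,8)$. It contains $u=(u_k)$ and is normalized by the sequence $\tau:=(T_\eps)$. Let
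$V=(V_k)$ be given by $V_k:=S(X^{\eta^2},T_\eta,1/\eta)$. Each $V_k$ lies in $\Gamma_0$ and is supported in
$[2,4]$. By (\ref{linear}) and comparison with a Riemann sum,
$$V=\Id+\eta\,\xi+O(\eta^2),\qquad\mbox{where}\quad\xi(y):=\int_0^1X(y-h)\,dh.$$
Fix an integer $K\geq s$. By the invertibility of Vandermonde matrices, there are integers $n_1,\ldots,n_K$
such that $n_0:=\sum_{i=1}^K n_i\,i>0$ and $\sum_{i=1}^K n_i\,i^l=0$ for $2\leq l\leq K$.

\begin{lem}\label{slot}
There is an integer $q$ with the following property. For every $N\geq1$, one can find
$a_1,b_1,\ldots,a_q,b_q$ in $\cN$ such that
\begin{equation}\label{eq-slot}
u^{n_0N}=\prod_{i=1}^K[V,\tau^{iN}]^{n_i}\cdot\prod_{l=1}^q[a_l,b_l].
\end{equation}
\end{lem}

\begin{proof}
Let $W$ be the first product, $n:=n_0N$ and $e:=W^{-1}u^n$. The constants in $O(\cdot)$ may depend on $N$.
By (\ref{linear}), Taylor's formula and the inequality $\eps^{K+1}\leq\eta$,
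$$W=\Id+\eta\sum_{i=1}^K n_i\big(\xi-\xi(\cdot-iN\eps)\big)+O(\eta^2)=\Id+nt\,D\xi+O(\eta^2).$$
Since $D\xi=X-X(\cdot-1)$, the same expansion holds for $u^n=[X^{nt},T_1]$. Thus $e=\Id+O(\eta^2)$.

For elements of $\cN$ depending on $N$, write $v\sim w$ if $v^{-1}w$ is a product of commutators of elements of
$\cN$ whose number is bounded independently of $N$. This equivalence relation is compatible with products
and inverses, and $vw\sim wv$. We have to show that $e\sim\Id$.

By (\ref{linear}), both $S_0:=S(X^{nt},\tau,1/\eps)$ and $S_i:=S(V,\tau,iN)$ belong to $\cN$. Identity
(\ref{tel1}) gives $u^n\sim[S_0,\tau]$ and $[V,\tau^{iN}]\sim[S_i,\tau]$. Moreover, for $v,w$ in $\cN$,
$$[vw,\tau]=v[w,\tau]v^{-1}[v,\tau]\sim[v,\tau]\,[w,\tau].$$
Since the $n_i$ do not depend on $N$, we get $e\sim[v,\tau]$ for $v:=S_0\prod_{i=1}^K S_i^{-n_i}\in\cN$.

Commutators in $\cN$ are of the form $\Id+O(\eta^2)$, hence so is $[v,\tau]$. By (\ref{linear}), the function
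$\nu:=v-\Id$ then satisfies $\nu-\nu(\cdot-\eps)=O(\eta^2)$. As $\nu$ vanishes outside $(1,8)$, adding up
$7/\eps$ translates of this estimate gives $\nu=O(\eta^2/\eps)$. Consequently, $S:=S(v,T_\eta,\eps/\eta)$
belongs to $\cN$, and (\ref{tel1}) yields $[v,\tau]\sim[S,T_\eta]$. Finally, let $Y$ be a smooth vector field
with compact support in $(1,8)$ that equals $\partial_y$ on a fixed neighborhood of the supports of the terms
of $S$. Then $[S,T_\eta]=[S,Y^\eta]$, which is a commutator in $\cN$.
\end{proof}

\noindent{\bf Adding extra generators.} We choose $k_1,N_1,k_2,N_2,\ldots$ in this order. The integer $N_m$
will be specified below in terms of $k_1,\ldots,k_m$. Denote by $a_{l,m,k}$ and $b_{l,m,k}$ the terms of the
sequences given by Lemma \ref{slot} for $N=N_m$. We take $k_j$ equal to three times a power of $2$, and so large
that $k_j/3>k_{j-1}+2^j$ and that, for all $m<j$ and $l\leq q$:

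\vspace{0.1cm}

\noindent -- one has $KN_m\,\eps(k_j)<1$, and (\ref{eq-slot}) holds for $N=N_m$ at the index $k_j$;

\vspace{0.1cm}

\noindent -- the maps $a_{l,m,k_j}^{\langle k_j+2^m\rangle}$ and $b_{l,m,k_j}^{\langle k_j-2^m\rangle}$ are
$4^{-j}$-close to the identity in class $C^{s-1/j}$.

\vspace{0.1cm}

\noindent The last condition can be met by (\ref{scale}), since $\eta\,\eps^{1-r}=O(k\eps^{s-r})$. Set
$$\bar V:=\prod_jV_{k_j}^{\langle k_j\rangle},\qquad
\bar a_l:=\prod_j\prod_{m<j}a_{l,m,k_j}^{\langle k_j+2^m\rangle},\qquad
\bar b_l:=\prod_j\prod_{m<j}b_{l,m,k_j}^{\langle k_j-2^m\rangle}.$$
In each product, the factors occupy different slots, and their $C^r$ distances to the identity are summable
for every $r<s$. Hence the group $\Gamma$ generated by $\Gamma_0$, $f$, $\bar V$ and the $\bar a_l,\bar b_l$
lies in $\bigcap_{r<s}\Diff^r_+([0,1])$.

\vspace{0.3cm}

\noindent{\bf The distortion estimate.} Fix $m$. If $\Delta^{-2^m}\bar a_l\Delta^{2^m}$ and
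$\Delta^{2^m}\bar b_l\Delta^{-2^m}$ both act nontrivially on some slot, then
$$k_j-k_{j'}+2^{m'}+2^{m''}=2^{m+1}\qquad\mbox{for some } m'<j \mbox{ and } m''<j'.$$
For $j<j'$, the left-hand side is negative. For $j>j'$, the equality would put $k_j$ at distance less than
$k_j/3$ from a power of $2$, which is impossible. Thus $j=j'$, and then $m'=m''=m<j$. The commutator of these
two maps is therefore $\prod_{j>m}[a_{l,m,k_j},b_{l,m,k_j}]^{\langle k_j\rangle}$. Let
$$F_m:=\prod_{j\leq m}u_{k_j}^{\langle k_j\rangle}\in\Gamma_0,\qquad
G_m:=\prod_{j\leq m}V_{k_j}^{\langle k_j\rangle}\in\Gamma_0.$$
Reading (\ref{eq-slot}) in the slots $k_j$ with $j>m$, we obtain
$$f^{n_0N_m}=F_m^{n_0N_m}\cdot\prod_{i=1}^K\big[G_m^{-1}\bar V,\,T_1^{iN_m}\big]^{n_i}\cdot
\prod_{l=1}^q\big[\Delta^{-2^m}\bar a_l\Delta^{2^m},\,\Delta^{2^m}\bar b_l\Delta^{-2^m}\big].$$
The powers of $F_m$ and of $T_1$ have logarithmic length in $\Gamma_0$. So the right-hand side has length at
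most $C_m(1+\log N_m)$, where $C_m$ depends only on $k_1,\ldots,k_m$. We take $N_m$ so large that this bound is
less than $N_m/m$. Then $f$ is distorted in $\Gamma$, and Theorem A is proved.


\section{A criterion for distortion in class $C^{1+\alpha}$}\label{s-crit}

Fix $0\leq\alpha<1$, with the convention $C^{1+0}=C^1$. For a diffeomorphism $u$ between intervals, let
$$\|u\|:=\sup_{x\neq y}\frac{|\log Du(x)-\log Du(y)|}{|x-y|^\alpha}.$$
We denote by $\diff^{1+\alpha}$ the set of diffeomorphisms of $[0,1]$ for which this quotient tends uniformly
to $0$ with $|x-y|$. This is the $C^{1+\alpha}$ closure of $\Diff^\infty_+([0,1])$, and it is a topological
group. It contains $\Diff^{1+\beta}_+([0,1])$ for $\beta>\alpha$, and $\diff^1=\Diff^1_+([0,1])$. We will use
three elementary facts about $C^{1+\alpha}$ diffeomorphisms of $[0,1]$.

\vspace{0.15cm}

\noindent(N1) If $\sum\|u_i\|\leq1/4$, then $\|u_1^{\pm1}\cdots u_n^{\pm1}\|\leq4\sum\|u_i\|$.

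\vspace{0.15cm}

\noindent(N2) If $\|u\|\leq1$, then $\|\sigma u\sigma^{-1}\|\leq C\|u\|$, where $C$ depends only on a bound for
the $C^3$ norms of $\sigma^{\pm1}$.

\vspace{0.15cm}

\noindent(N3) Let the $u_k$ be supported in compact subintervals of $(0,1)$ with disjoint interiors. Suppose
that $\|u_k\|$ is bounded and, if $\alpha=0$, tends to $0$. Then $\prod u_k$ is a $C^{1+\alpha}$
diffeomorphism and $\|\prod u_k\|\leq2\sup\|u_k\|$.

\vspace{0.15cm}

\noindent The first follows from $\|uv\|\leq\|v\|+e^{\|v\|}\|u\|$ and $\|u^{-1}\|\leq e^{\|u\|}\|u\|$. For the
second, write $\log D(\sigma u\sigma^{-1})\circ\sigma=\log Du+(\log D\sigma\circ u-\log D\sigma)$, and note
that the last term has derivative $O(\|u\|)$. For the third, use that $Du_k=1$ at the ends of the intervals.

\vspace{0.3cm}

\noindent{\bf Small commutators.} The first half of the next proof is a one-dimensional variant of Mather's
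fixed point argument \cite{Ma}. The second half makes both entries of each commutator small.

\begin{lem}\label{small}
Let $I\subset\mathrm{int}(J)$, where $I,J$ are compact subintervals of $(0,1)$. There are constants $A,C$ such
that every $u$ supported in $I$, with $\|u\|$ small enough, is a product of $A$ commutators of $C^{1+\alpha}$
diffeomorphisms that are supported in $J$ and have norm at most $C\|u\|^{1/2}$.
\end{lem}

\begin{proof}
Divide $I$ into $A$ equal intervals, and let $\sigma_j$ be the increasing affine map from $I$ onto the $j^{th}$
one. Since $\sigma_j$ has a fixed point in $I$, it extends to the time-1 map of a smooth flow supported in $J$.
For $w$ supported in $I$ with $\|w\|\leq1$, set $w_t:=\Id+t(w-\Id)$ and
$$v_j:=w_{j/A}\,w_{(j-1)/A}^{-1}=\Id+\tfrac1A(w-\Id)\circ w_{(j-1)/A}^{-1},\qquad
v_j':=\sigma_jv_j\sigma_j^{-1}.$$
Then $w=v_A\cdots v_1$. Define $\Psi(w):=v_A'\cdots v_1'$.

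We have $\log Dv_j=\Phi_j(\log Dw)\circ w_{(j-1)/A}^{-1}$, where $\Phi_j(x)$ is the increment of
$\log(1+t(e^x-1))$ between $t=(j-1)/A$ and $t=j/A$. On $[-1,1]$, the function $\Phi_j$ has Lipschitz constant
$O(1/A)$. Hence, for a universal constant $C_0$, we have $\|v_j\|\leq C_0\|w\|/A$, and (N3) gives
$\|\Psi(w)\|\leq2C_0A^{\alpha-1}\|w\|$. The formula for $v_j$ also shows that $\Psi$ has Lipschitz constant
$O(A^{-2})$ for the uniform distance. Fix $A$ so large that this constant and $2C_0A^{\alpha-1}$ are at most
$1/8$.

Let $\delta:=\|u\|>0$ be small. By (N1), the map $w\mapsto u\Psi(w)$ preserves the set $\{\|w\|\leq8\delta\}$,
and it contracts the uniform distance. The iterates $w^{(n)}$ of the identity thus converge uniformly. We claim
that the functions $\log Dw^{(n)}$ are equicontinuous. This is clear if $\alpha>0$. If $\alpha=0$, let
$\Omega_u$ be the modulus of continuity of $\log Du$, and let $\Omega$ be the supremum of those of the
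$\log Dw^{(n)}$. Then $\Omega$ is bounded, and the estimate on $\Phi_j$ gives
$$\Omega(t)\leq\Omega_u(et)+\tfrac18\,\Omega(eAt).$$
Hence $\Omega(0^+)=0$, as claimed. The limit $w$ is therefore a $C^{1+\alpha}$ diffeomorphism, with
$\|w\|\leq8\delta$ and $w=u\Psi(w)$. Letting $P_j:=v_A'\cdots v_j'$, we get
$$u=w\,\Psi(w)^{-1}=\big(P_A\,(v_A'^{-1}v_A)\,P_A^{-1}\big)\cdots\big(P_1\,(v_1'^{-1}v_1)\,P_1^{-1}\big).$$

Now let $M:=\lceil\delta^{-1/2}\rceil$, and let $b$ be the time-$1/M$ map of the flow defining $\sigma_j$. Then
$\|b\|=O(\delta^{1/2})$, and $\|S(v_j,b,M)\|=O(M\delta)=O(\delta^{1/2})$ by (N1) and (N2). By (\ref{tel2}),
$v_j'^{-1}v_j$ is a commutator of two maps of norm $O(\delta^{1/2})$ supported in $J$. By (N1), so is its
conjugate by $P_j$.
\end{proof}

\noindent{\bf Storing a sequence in finitely many generators.} Consider compact intervals $E_k,W_k$ in $(0,1)$,
where $E_k\subset\mathrm{int}(W_k)$ and the $W_k$ have disjoint interiors. We say that $E:=\bigcup E_k$ is
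{\em admissible} in either of two cases: there is a single index $k$; or $\alpha=0$, the index runs over
$\mathbb N$, and $|E_k|/\mathrm{dist}(E_k,\partial W_k)\to0$.

\begin{lem}\label{store}
Let $E$ be admissible. There are numbers $\delta_m>0$ and $\ell_m$ with the following property. If
$z_m\in\Diff^{1+\alpha}_+([0,1])$ is supported in $E$ and $\|z_m\|\leq\delta_m$ for each $m\geq1$, then there is
a finite subset of $\Diff^{1+\alpha}_+([0,1])$ with respect to which $|z_m|\leq\ell_m$ for all $m$.
\end{lem}

\begin{proof}
Shrink $W_k$ to make it concentric with $E_k$. Enlarge the $E_k$ about their centers, by a common factor, to
intervals $J_k\subset\mathrm{int}(W_k)$. Let $Y=\partial_z$ for a flat chart $z$ of $[0,1]$. Define $\psi$ on
$W_k$ as the affine copy of a map $Y^{t_k}$ that moves $J_k$ off itself, and as the identity elsewhere. In the
infinite case we may take $t_k\to0$. Thus $\psi$ is a $C^{1+\alpha}$ diffeomorphism, and the intervals
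$\psi^i(J_k)$ are pairwise disjoint.

Given maps $a_m,b_m$ supported in $\bigcup J_k$, set
\begin{equation}\label{ab}
a:=\prod_m\psi^{2^m}a_m\psi^{-2^m},\qquad b:=\prod_m\psi^{-2^m}b_m\psi^{2^m}.
\end{equation}
Since $2^i+2^j=2^{m+1}$ forces $i=j=m$, for all $m,M\geq1$ we have
\begin{equation}\label{read}
[a_m^M,b_m^M]=\big[\psi^{-2^m}a^M\psi^{2^m},\,\psi^{2^m}b^M\psi^{-2^m}\big].
\end{equation}
By (N2), applied in each rescaled $W_k$, the $m^{th}$ factors in (\ref{ab}) have norms at most $C_m\|a_m\|$ and
$C_m\|b_m\|$. If these numbers are at most $2^{-m}$, then $a$ and $b$ are $C^{1+\alpha}$ diffeomorphisms.

Apply Lemma \ref{small} to the restriction of $z_m$ to each $E_k$, after rescaling $(E_k,J_k)$ to a fixed pair
$(I,J)$. In the infinite case, the norm is scale invariant, and the norms of these restrictions tend to $0$
as $k\to\infty$ because $Dz_m$ is uniformly continuous. By (N3), $z_m$ is a product of $A$ commutators of maps
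supported in $\bigcup J_k$, with norms $O(\delta_m^{1/2})$. For $\delta_m$ small enough, we can store these maps
in $A$ pairs $(a,b)$. Then (\ref{read}) gives the claim with $\ell_m:=A(4+2^{m+3})$.
\end{proof}

The next statement is analogous to a theorem of Le Roux and Mann \cite{LM}.

\begin{lem}\label{countable}
Every sequence $h_m\in\diff^{1+\alpha}$ of maps with compact support in $(0,1)$ is contained in a finitely
generated subgroup of $\Diff^{1+\alpha}_+([0,1])$.
\end{lem}

\begin{proof}
Take a smooth diffeomorphism, tangent to the identity at $0$ and $1$, under which all of $(0,1)$ is attracted
to $1/2$. Conjugating by its powers, we may assume that each $h_m$ has compact support in the interior of
$E:=[1/4,3/4]$. Let $(X_m)$ be a $C^\infty$-dense sequence among the smooth vector fields supported in $E$.
For $n$ large, $\|X_m^{1/n}\|\leq\delta_m$. So, by Lemma \ref{store}, the group $G$ generated by all the
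$X_m^1$ lies in a finitely generated group.

The group of compactly supported $C^\infty$ diffeomorphisms of an open interval is simple \cite{Th,Ep}, hence
generated by time-1 maps of flows. It follows that each $h_m$ is a $C^{1+\alpha}$ limit of elements of $G$.
Choose $\gamma_m\in G$ with $\|\gamma_m^{-1}h_m\|\leq\delta_m$, and apply Lemma \ref{store} again.
\end{proof}

We deduce a counterpart of Theorem 2 of \cite{EM}, which deals with the class $C^\infty$ and a common compact
support.

\begin{lem}\label{criterion}
Let $f,g,h_j\in\diff^{1+\alpha}$, where $g$ is $C^{1+\alpha}$-distorted and each $h_j$ agrees near each endpoint
with a power of $f$. Suppose that $f_j:=h_jfh_j^{-1}$ converges to $g$. Suppose also that there is an admissible
set $E$ such that, for each $n\geq1$, one has $f_j^n=g^n$ outside $E$ for all large $j$. Then $f$ is
$C^{1+\alpha}$-distorted.
\end{lem}

\begin{proof}
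Let $n_m:=m\ell_m$. For a large index $j=j(m)$, the map $z_m:=g^{-n_m}f_j^{n_m}$ is supported in $E$ and
$\|z_m\|\leq\delta_m$. Fix two elements of $\diff^{1+\alpha}$, each equal to $f$ near one endpoint and to the
identity near the other. Multiplying $h_j$ by powers of these makes its support compact in $(0,1)$. By Lemmas
\ref{store} and \ref{countable}, there is thus a finitely generated group containing $f,g$ and all the $h_j$, in
which $g$ is distorted and $|z_m|\leq\ell_m$. There, $f^{n_m}$ is conjugate to $g^{n_m}z_m$. The stable length
is homogeneous and invariant under conjugacy, so that of $f$ is at most $(|g^{n_m}|+\ell_m)/n_m$. This tends
to~$0$.
\end{proof}

\noindent{\bf Producing conjugates.} A {\em component} of $f$ is a connected component of the set
$\{x:f(x)\neq x\}$. Below, we spread an obstruction to conjugacy over many fundamental domains. In class $C^1$,
this idea appears in \cite{BCVW,Fa,EN1}.

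\begin{lem}\label{link}
Let $(a,b)$ be a component of $f\in\diff^{1+\alpha}$, with $Df(a)=Df(b)=1$. Let $g$ be a diffeomorphism of
$[a,b]$, of the same regularity, that agrees with $f$ near $a$ and $b$. Assume that $(g-\Id)(f-\Id)\geq0$ and
that $g=\Id$ on a nondegenerate compact interval $P\subset(a,b)$. Let $O\subset(a,b)$ be a neighborhood of the
set $F$ of fixed points of $g$ in $(a,b)$.

Then there is $h\in\diff^{1+\alpha}$, supported in $[a,b]$, whose restriction to $[a,b]$ agrees near each end
with a power of $f$, and such that $hfh^{-1}$ equals $g$ on $[a,b]\setminus O$ and is as $C^{1+\alpha}$-close
to $g$ on $[a,b]$ as we wish.
\end{lem}

\begin{proof}
By symmetry, we may assume that $f>\Id$ on $(a,b)$. Take smooth functions $\chi,\zeta$ with values in $[0,1]$,
as follows: $\chi$ has compact support in $O$ and equals $1$ on $F$, while $\zeta$ has compact support in
$\mathrm{int}(P)$ and equals $1$ on a nondegenerate interval $Q$. For small $0<\delta\leq\eta$, consider the
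vector field $Z_\delta:=\eta-(\eta-\delta)\zeta$ on the line. Let $g_\delta$ be equal to $Z_\delta^1$ on $P$ and
to $g+\eta\chi$ elsewhere. This is a diffeomorphism of $[a,b]$ without interior fixed points. It agrees with $g$
outside $O$, and it tends to $g$ as $\eta\to0$, uniformly in $\delta$. We now fix $\eta$.

Let $T$ be the unit translation. There is a unique diffeomorphism $\theta_\delta:(a,b)\to\R$ that conjugates
$g_\delta$ to $T$ and equals $\int_{\min P}^x 1/Z_\delta$ on $P$. We have $\theta_\delta=\theta_\eta$ to the left
of $P$ and $\theta_\delta=\theta_\eta+k$ to the right of $P$, where $k:=\int_P(1/Z_\delta-1/\eta)$. As $k$ is
continuous in $\delta$ and diverges when $\delta\to0$, we may let $\delta\to0$ along values for which $k$ is an
integer.

Let $\theta^-$ and $\theta^+$ be the conjugacies from $f|_{(a,b)}$ to $T$ that agree with $\theta_\eta$ near $a$
and near $b$, respectively. Then $\theta^+(\theta^-)^{-1}=\Id+\mu$, where $\mu$ is $1$-periodic and independent
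of $\delta$, and $D\mu>-1$. On $Q$, the map $\theta_\delta$ is affine with slope $1/\delta$. Choose a smooth
function $\lambda:\R\to[0,1]$ that passes from $0$ to $1$ within the middle third of $\theta_\delta(Q)$, with
$D^i\lambda=O(\delta^i)$. For small $\delta$, the map $H:=\Id+\lambda\mu$ is a diffeomorphism of $\R$, and
$\log DH$ is bounded in $C^\alpha$ independently of $\delta$. Moreover,
$$HTH^{-1}-T=\big((\lambda\circ T-\lambda)\,\mu\big)\circ H^{-1}.$$
This function has $C^{1+\alpha}$ norm $O(\delta)$, and it vanishes outside a neighborhood of bounded radius of
that middle third.

Put $h:=\theta_\delta^{-1}H\theta^-$. Then $hfh^{-1}=\theta_\delta^{-1}(HTH^{-1})\theta_\delta$ differs from
$g_\delta$ only inside $Q$. By rescaling, the difference has $C^{1+\alpha}$ norm $O(\delta^{1-\alpha})$, which
tends to $0$. Finally, $h=\Id$ near $a$ and $h=f^{-k}$ near $b$. Since $Df(b)=1$, extending $h$ by the identity
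gives an element of $\diff^{1+\alpha}$.
\end{proof}


\section{Distortion in class $C^{1+\alpha}$ for $0<\alpha<1$}

Here we prove part (ii) of Theorem B.

\vspace{0.3cm}

\noindent{\bf A model near the endpoints.} Suppose that $f$ is not the identity near $0$. By a theorem of
Takens \cite{Ta}, its germ is $C^\infty$ conjugate to the time-1 map of
$\pm x^{k+1}(1+\mu x^k)^{-1}\partial_x$, for some $k\geq1$ and $\mu\in\R$. The change of variable
$x\mapsto x(1-k\mu x^k\log x)^{-1/k}$ sends this field to $\pm x^{k+1}\partial_x$, and its second derivative is
$O(|\log x|)$. So, after a conjugacy in $\diff^{1+\alpha}$, the germ of $f$ becomes $z\mapsto z\pm1$ in the
coordinate $z=-1/(kx^k)$. We do the same at $1$.

Choose $d<1/4$ such that, on each of $(0,2d]$ and $[1-2d,1)$, the map $f$ is either the identity or free of
fixed points. If the germ at $0$ is nontrivial, extend $z$ to a smooth coordinate $(0,d)\to\R$ that agrees with a
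flat chart near $d$, and let $g$ be $z\mapsto z\pm1$ on $(0,d)$. Proceed likewise at $1$, and let $g=\Id$
elsewhere. Then $g=f$ near the endpoints. The maps $z\mapsto2z$ are smooth and conjugate $g$ to $g^2$, so $g$ is
distorted.

\vspace{0.3cm}

\noindent{\bf Approaching the model.} Let $\eps>0$. Since $f\in\diff^{1+\alpha}$, its restriction to all but
finitely many components has norm at most $\eps$. Let $(a,b)$ be one of the exceptions, among which we include
any component adjacent to $0$ or $1$.

If $a>0$, then on $[a,a+t]$ the H\"older constant of $Df$ is $o(1)$ as $t\to0$. Hence $Df-1=o(t^\alpha)$ and
$f-\Id=o(t^{1+\alpha})$ there. So, for a fixed cut-off function $\chi\geq0$ equal to $1$ near $0$, the function
$\chi((x-a)/t)\,(f(x)-x)$ tends to $0$ in $C^{1+\alpha}([a,b])$. Add it to $g$, and do the same at $b$ if $b<1$.
The resulting map satisfies the hypotheses of Lemma \ref{link}, and its fixed points in $(a,b)$ lie in
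$[d,1-d]$.

Let $h$ be the product of the conjugacies that the lemma provides on these finitely many components. The maps
$hfh^{-1}$ and $g$ have derivative $1$ at the fixed points of $f$. Hence we can arrange that $hfh^{-1}$ is
$O(\eps)$-close to $g$ on $[0,1]$ and equals $g$ outside $[d-\eps,1-d+\eps]$. For fixed $n$ and small $\eps$,
the first $n$ iterates under $g$ of a point outside $E:=[d/2,1-d/2]$ avoid that interval. Lemma
\ref{criterion} then shows that $f$ is $C^{1+\alpha}$-distorted.


\section{Distortion in class $C^1$}

We turn to part (i) of Theorem B, so that $\alpha=0$. We may assume that $f\neq\Id$. No normal form is
available for the germs. Instead, we will make $f$ agree, outside an admissible set, with a map to which Lemma
\ref{binomial} applies. Limits over a countable family are understood along complements of finite sets.

\vspace{0.3cm}

\noindent{\bf Cutting into blocks.} Use one orbit to divide each component $U$ into fundamental domains. We
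group these into {\em blocks}, leaving a single spare domain between any two consecutive blocks. Let $L(B)$
denote the number of domains in the block $B$. Start with a block for which
$L=4+\lfloor(\sup_U|\log Df|)^{-1/2}\rfloor$, and proceed outwards in both directions. A block with $L$ domains
is followed by one with $L+1$ domains if $|\log Df|\leq L^{-2}$ on all of $U$ beyond it, and by one with $L$
domains otherwise. Since $Df=1$ at the fixed points, over the blocks of all components we have
\begin{equation}\label{blocks}
L(B)\to\infty\qquad\mbox{and}\qquad L(B)\,\max_B|\log Df|\to0.
\end{equation}

Each block $B$ has a $C^1$ parametrization $\phi_B:[0,1]\to B$ in which $f$ reads $x\mapsto x\pm1/L$, and such
that $\|\phi_B\|\to0$. Indeed, define $\phi_B$ on $[0,1/L]$ so that $\log D\phi_B$ is affine, with the slope
that makes the equivariant extension $C^1$. The chain rule gives $\|\phi_B\|=O(L\max_B|\log Df|)$.

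\vspace{0.3cm}

\noindent{\bf The model.} For each $\theta\in(0,1/5]$, fix a flat chart $z_\theta$ of $[0,1]$ that is the
identity on $[\theta,1-\theta]$. In the coordinate $\pm z_\theta$, consider the four maps of Lemma
\ref{binomial} with $\sigma=L^{-1/2}$. For fixed $\theta$, they tend to the identity in class $C^1$ as
$L\to\infty$. This remains true for $\theta=\theta(L)$ tending to $0$ slowly enough, and we may also require
that $L\,\theta(L)\to\infty$.

Transport these maps to each block by $\phi_B$, using the sign of $f-\Id$, and extend them by the identity
outside the blocks. As $\|\phi_Bu\phi_B^{-1}\|\leq\|u\|+2\|\phi_B\|$, fact (N3) shows that we obtain $C^1$
diffeomorphisms $p_\pm,w,g$ of $[0,1]$. By Lemma \ref{binomial}, $g$ is $C^1$-distorted. In the interior of each
block, $g$ moves every point in the same direction as $f$. Moreover, $g=f$ on the {\em core}
$\phi_B([\theta+1/L,1-\theta-1/L])$.

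Enumerate the spare domains of all components as $P_1,P_2,\ldots$ Let $B,B'$ be the blocks to the left and to
the right of $P_k$, with parameters $\theta,\theta'$. Denote by $E_k'$ the interval between their cores, and set
$$E_k:=[\phi_B(1-2\theta),\phi_{B'}(2\theta')],\qquad W_k:=[\phi_B(1/2),\phi_{B'}(1/2)].$$
By (\ref{blocks}), the fundamental domains in $B\cup P_k\cup B'$ have comparable lengths, uniformly in $k$.
Also, $|L(B)-L(B')|\leq1$. Therefore
$$|E_k|/\mathrm{dist}(E_k,\partial W_k)=O(\theta+\theta'+1/L(B))\longrightarrow0,$$
and $E:=\bigcup E_k$ is admissible.

\vspace{0.3cm}

\noindent{\bf Approaching the model.} Let $g_j$ be the diffeomorphism equal to $g$ on
$E_1'\cup\cdots\cup E_j'$ and to $f$ elsewhere. It differs from $g$ only on $\bigcup_{k>j}E_k'$, where $Df$ and
$Dg$ tend uniformly to $1$ as $j\to\infty$. Hence $g_j\to g$. The only fixed points of $g_j$ in the components
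of $f$ are the points of $P_1\cup\cdots\cup P_j$. Since $g$ fixes this set pointwise, it has a neighborhood
$O_j$ such that $g^{-i}(O_j)\subset E$ for $0\leq i\leq j$.

Apply Lemma \ref{link} to $g_j$ on each component that contains one of $P_1,\ldots,P_j$. This gives $h_j$, equal
near each endpoint to a power of $f$, such that $f_j:=h_jfh_j^{-1}$ converges to $g$ and
\begin{equation}\label{agree}
f_j=g\qquad\mbox{outside}\quad O_j\cup\bigcup_{k>j}E_k'.
\end{equation}

Fix $n$. A point $x\notin E$ is either fixed by $f$, $f_j$ and $g$, or it lies in $\phi_B((2\theta,1-2\theta))$
for some block $B$. In the latter case, the points $x,g(x),\ldots,g^n(x)$ stay in $B$, and they avoid $O_j$ if
$j\geq n$. If $L\theta\geq n+1$, they even stay in the core. Only finitely many blocks fail this inequality,
and for large $j$ they meet no $E_k'$ with $k>j$. By (\ref{agree}), $f_j^n=g^n$ outside $E$ for all large $j$.
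Lemma \ref{criterion} now finishes the proof of Theorem B.

\begin{rem}\label{circle}
An element $f\in\Diff^1_+(\mathrm S^1)$ without hyperbolic periodic points is also distorted. If $f$ has a
periodic point, cut the circle there and apply the above to a power of $f$. All the generators we used have
derivative $1$ at both endpoints, so they act on the circle.

Otherwise, by \cite{Na14}, some conjugates of $f$ converge to a rotation in class $C^1$. Fix two proper closed
arcs whose interiors cover the circle. We can then find $n_m\geq m\ell_m$ and $h_m$ such that
$h_mf^{n_m}h_m^{-1}$ is a product of two maps of norm at most $\delta_m$, one supported in each arc. Each $h_m$
is a finite product of maps supported in these arcs. Apply Lemmas \ref{store} and \ref{countable} in two slightly
larger arcs. In the resulting group, $f$ has stable length at most $2\ell_m/n_m\leq2/m$ for all $m$.
\end{rem}


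\section{Distortion in class $C^{1+\omega}$}

The diffeomorphism of Theorem C is of the kind considered in \cite{Na,DE}. Let $z$ be a flat chart of
$[1/3,2/3]$, and let $T$ and $H$ be the maps $z\mapsto z+1$ and $z\mapsto2z$. Choose smooth vector fields $X,Y$
supported in $E:=\{0\leq z\leq1\}$ such that $u:=[X^1,Y^1]\neq\Id$, and set $f:=uT$.

For $N=2^i$, let $X_N$ be the field on $E$ made of $N$ consecutive copies of $X$, each pushed forward by an
affine map of ratio $1/N$ in the coordinate $z$. Define $Y_N$ in the same way. Then
\begin{equation}\label{renorm}
f^N=u\,(TuT^{-1})\cdots(T^{N-1}uT^{1-N})\,T^N=H^i\,[X_N^1,Y_N^1]\,T\,H^{-i}.
\end{equation}
The commutator consists of $N$ copies of $u$, so the variation of the logarithm of its derivative grows linearly
with $N$. The other factors contribute $O(\log N)$. Hence $f$ is $C^{1+bv}$-undistorted, as is known from
\cite{Na}.

Let $\psi$ be the smooth map associated with $E$ in the proof of Lemma \ref{store}. For powers of two $N_m$ to be
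chosen, let
$$M_m:=\lceil N_m/m\rceil,\qquad a_m:=X_{N_m}^{1/M_m},\qquad b_m:=Y_{N_m}^{1/M_m}.$$
The images of $X_N$ and $Y_N$ under $\psi^{\pm2^m}$ have first derivative $O(1)$ and second derivative $O(N)$,
with constants depending only on $m$. So, if $v$ is the $m^{th}$ factor of either product in (\ref{ab}), then
$$|Dv(x)-Dv(y)|\leq\frac{C_m}{M_m}\min\{1,N_m|x-y|\}\leq\frac{m\,C_m}{N_m\,\omega(1/N_m)}\;\omega(|x-y|),$$
where the second inequality uses concavity. Since $N\omega(1/N)\to\infty$, we can take $N_m\geq4^m$ so that the
last quotient is at most $2^{-m}$. The maps $a,b$ of (\ref{ab}) are then $C^{1+\omega}$ diffeomorphisms.

In the group $\langle f,T,H,\psi,a,b\rangle$, identity (\ref{read}) shows that
$[X^1_{N_m},Y^1_{N_m}]=[a_m^{M_m},b_m^{M_m}]$ has length at most $4M_m+2^{m+3}$. By (\ref{renorm}), the stable
length of $f$ is at most $(4M_m+2^{m+3}+1)/N_m$, which tends to $0$. This proves Theorem C.


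\section{Appendix: an obstruction away from the endpoints}

Fix $0<\beta<1$. We build a $C^{1+\beta}$-undistorted diffeomorphism with compact support in $(0,1)$ and no
hyperbolic fixed point. By Theorem B, it is $C^{1+\alpha}$-distorted for all $\alpha<\beta$. (For $\beta=1$,
the map of the previous section plays this role.)

For $g\in\Diff^{1+\beta}_+([0,1])$, consider the bounded, upper semicontinuous function
$$\Theta_g(x):=\limsup_{y,z\to x,\ y\neq z}\frac{|\log Dg(y)-\log Dg(z)|}{|y-z|^\beta}.$$
The chain rule gives $\Theta_{gh}\leq\Theta_h+(\Theta_g\circ h)\,(Dh)^\beta$. By Minkowski's inequality and a
change of variable, $L(g):=\|\Theta_g\|_{L^{1/\beta}}$ satisfies $L(gh)\leq L(g)+L(h)$.

Let $K\subset(0,1)$ be a Cantor set of positive measure, and let $Y=\partial_z$ for a flat chart $z$ of $[0,1]$.
On each gap $J$ of $K$ lying between two points of $K$, let $f$ be the affine copy of $Y^{|J|^\beta}$. Let
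$f=\Id$ elsewhere. By (N3), $f$ is a $C^{1+\beta}$ diffeomorphism, and $Df=1$ at all its fixed points.

Choose $x_0$ with $c:=DY(x_0)>0$. Then $\log DY^t(x_0)=ct+O(t^2)$, while $\log DY^t(0)=0$. Every point of $K$
is a limit of gaps whose lengths tend to $0$. Taking $t=n|J|^\beta$, we get $\Theta_{f^n}\geq cn$ on $K$. Hence
$L(f^n)\geq c\,n\,\mathrm{Leb}(K)^\beta$, and $f$ is $C^{1+\beta}$-undistorted.


\begin{small}
\begin{thebibliography}{99}

\bibitem{Av} A. Avila. Distortion elements in $\Diff^\infty(\R/\Z)$. arXiv:0808.2334.

\bibitem{BCVW} C. Bonatti, S. Crovisier, G. Vago \& A. Wilkinson. Local density of diffeomorphisms with large
centralizers. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41} (2008).

\bibitem{CF} D. Calegari \& M. Freedman. Distortion in transformation groups. {\em Geom. Topol.} {\bf 10} (2006).

\bibitem{DE} L. Dinamarca \& M. Escayola. Examples of distorted interval diffeomorphisms of intermediate
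regularity. {\em Ergodic Theory Dynam. Systems} (2022); arXiv:2012.00181.

\bibitem{Ep} D. B. A. Epstein. Commutators of $C^\infty$-diffeomorphisms. {\em Comment. Math. Helv.} {\bf 59}
(1984).

\bibitem{EM} H. Eynard-Bontemps \& E. Militon. Almost reducibility, distortion and local perfection for
diffeomorphisms of one-manifolds. arXiv:2507.13770.

\bibitem{EN1} H. Eynard-Bontemps \& A. Navas. All, most, some? On diffeomorphisms of the interval that are
distorted and/or conjugate to powers of themselves. {\em Proc. Edinb. Math. Soc.} (2025); arXiv:2405.11366.

\bibitem{EN2} H. Eynard-Bontemps \& A. Navas. How (not) to prove (un)distortion for diffeomorphisms of
one-manifolds. arXiv:2607.04001.

\bibitem{Fa} \'E. Farinelli. Conjugacy classes of diffeomorphisms of the interval in $C^1$-regularity.
{\em Fund. Math.} {\bf 237} (2017).

\bibitem{Gr} M. Gromov. {\em Asymptotic invariants of infinite groups.} London Math. Soc. Lecture Note Ser.
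{\bf 182} (1993).

\bibitem{LM} F. Le Roux \& K. Mann. Strong distortion in transformation groups. {\em Bull. Lond. Math. Soc.}
{\bf 50} (2018).

\bibitem{Ma} J. Mather. Commutators of diffeomorphisms, II. {\em Comment. Math. Helv.} {\bf 50} (1975).

\bibitem{Na14} A. Navas. Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$.
{\em Compos. Math.} {\bf 150} (2014).

\bibitem{Na} A. Navas. (Un)distorted diffeomorphisms in different regularities. {\em Israel J. Math.} (2021);
arXiv:2004.07055.

\bibitem{Ta} F. Takens. Normal forms for certain singularities of vectorfields. {\em Ann. Inst. Fourier}
{\bf 23} (1973).

\bibitem{Th} W. Thurston. Foliations and groups of diffeomorphisms. {\em Bull. Amer. Math. Soc.} {\bf 80} (1974).

\end{thebibliography}
\end{small}

\end{document}
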